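# Subsystem entropies of arbitrary subshifts, and sofic shifts with no equal-entropy cover

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bland, McGoff and Pavlov proved that the SFT subsystems of a shift of finite type (SFT) over a countable amenable group have a dense set of entropies. They proved the analogue for sofic shifts, using SFT covers with arbitrarily small entropy gap. We extend their density theorems to all subshifts, down to a threshold that vanishes for sofic shifts and cannot be lowered in general. We also determine when their entropy gap can be made zero: every sofic shift has an SFT cover of equal entropy if and only if every finitely generated subgroup is virtually cyclic. For $\mathbb Z^d$ with $d\ge2$, this answers a question of Weiss in the negative.

## 1. Introduction

Throughout, $G$ is a countably infinite amenable group and $h$ denotes entropy, with $h(\varnothing)=0$. An *SFT cover* of a subshift $W$ is a factor map $\pi:X\to W$ from an SFT. Its *maximal entropy gap* is
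$$\mathcal H(\pi)=\sup\{h(Z)-h(\pi Z): Z\subset X\text{ a subshift}\}.$$

### Previous results

Extending work of Desai [De] on $\mathbb Z^d$, Bland, McGoff and Pavlov [BMP] proved the following.

* **Density.** If $X$ is an SFT (respectively, sofic) and $Y\subset X$ is a subshift, then the entropies of the SFTs (respectively, sofic shifts) between $Y$ and $X$ are dense in $[h(Y),h(X)]$. Moreover, every number in $[0,h(X)]$ is the entropy of some subshift of $X$.
* **Covers.** For every $\varepsilon>0$, every sofic shift has an SFT cover with $\mathcal H(\pi)<\varepsilon$.

The SFT case of density also follows from Frisch and Tamuz [FT], and Barbieri [Ba] had found SFT subsystems of arbitrarily small entropy. Huczek and Kopacz [HK, Theorem 3.1] proved density of subsystem entropies for strongly irreducible subshifts.

For $G=\mathbb Z$, covers with zero gap are classical [LM]. Weiss asked whether every sofic $\mathbb Z^d$-shift has an SFT cover of equal entropy (see [Bo]). This is still stated as open in the September 2026 paper [CGPV], which proves it for a large class of substitution-based shifts.

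### New results

Let $X\subset\mathcal A^G$ be a nonempty subshift and let $F\subset G$ be finite. Call $P\subset\mathcal A^F$ a *repair set* if for every $x\in X$ there is $x'\in X$ with $x'=x$ outside $F$ and $x'|_F\in P$. Let $\tau_X(F)$ be the least size of a repair set. The *repair entropy* of $X$ is
$$\rho(X)=\lim_{n\to\infty}\frac{\log\tau_X(F_n)}{|F_n|}\in[0,h(X)],$$
where $(F_n)$ is a Følner sequence. We show in Section 3 that the limit exists.

A *finite-type subsystem* of $X$ is the intersection of $X$ with an SFT. It is an SFT if $X$ is an SFT, and it is sofic if $X$ is sofic.

**Theorem A.** *Let $X$ be any nonempty $G$-subshift and let $Y\subset X$ be a subshift, possibly empty.*

1. *For every $r\in[h(Y),h(X)]$ with $r>\rho(X)$, there is a subshift $Z$ with $Y\subset Z\subset X$ and $h(Z)=r$.*
2. *The entropies of the finite-type subsystems $Z$ of $X$ that contain $Y$ are dense in $[\max\{\rho(X),h(Y)\},\,h(X)]$.*
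3. *If $\pi:X\to W$ is an SFT cover, then (1) and (2) hold with $h(W)$ in place of $\rho(X)$ and with the additional conclusion $\pi(Z)=W$.*

Sofic shifts have $\rho=0$, so part (2) contains both density theorems of [BMP]. We also have $\rho=0$ for strongly irreducible subshifts, for subshifts with a safe symbol (including all hereditary shifts), and for subshifts with subexponentially many extender sets. The same holds for all factors of finite products of these. The threshold $\rho(X)$ cannot be lowered in general (Remark 3.2).

Our second theorem decides exactly when the cover theorem of [BMP] can be improved to zero gap. Finite groups count as virtually cyclic.

**Theorem B.** *The following are equivalent.*

1. *Every sofic $G$-shift has an SFT cover $\pi$ with $\mathcal H(\pi)=0$.*
2. *Every sofic $G$-shift has an SFT cover of equal entropy.*
3. *Every finitely generated subgroup of $G$ is virtually cyclic.*

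*If (3) fails, in particular if $G=\mathbb Z^d$ with $d\ge2$, then there is a strongly irreducible sofic $G$-shift with a safe symbol all of whose SFT covers have strictly larger entropy.*

The counterexample is the shift of satisfiable systems of local constraints. An equal-entropy cover would force certain matrices of cylinder probabilities to have rank at most exponential in the boundary of a region. We show that their rank is exponential in its volume. For $\mathbb Z^d$ the proof uses only basic entropy theory.

## 2. Conventions and quoted results

The shift action is $(gx)_k=x_{kg}$. We write $L_F(X)=\{x|_F:x\in X\}$, and $[u]$ is the cylinder set of a pattern $u$. Fix an increasing Følner sequence $(F_n)$ that exhausts $G$. Thus $|KF_n\triangle F_n|=o(|F_n|)$ for every finite nonempty $K$. A finite set $F$ is *$(K,\varepsilon)$-invariant* if $|KF\triangle F|<\varepsilon|F|$.

We use these standard facts (see [KL] and [BMP, §2]):

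* Entropy is continuous along decreasing sequences of subshifts.
* Every nonempty subshift has a measure of maximal entropy (MME), whose entropy equals the topological entropy.
* Invariant measures lift through factor maps, and a lift has at least as much entropy.
* After a conjugacy of its domain, an SFT cover is a one-block map.

We also use two theorems.

**Ornstein–Weiss lemma** [KL, Theorem 4.38]. Let $f\ge0$ be a function on finite subsets of $G$ with $f(Fg)=f(F)$ and $f(F\cup F')\le f(F)+f(F')$. Then $f(F)/|F|$ converges as $F$ becomes more and more invariant.

**Tiling theorem** [DHZ]. For every finite nonempty $K$ and every $\varepsilon>0$, there is a partition of $G$ into right translates of finitely many $(K,\varepsilon)$-invariant shapes, each containing $e$, that has zero entropy. Zero entropy means the following. Label each site by the shape of its tile and its position in that tile. Then only $e^{o(|F_n|)}$ label patterns occur on the sets $F_ng$, $g\in G$.

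Finally, let $X$ be an SFT defined by patterns on a finite symmetric set $K\ni e$, and put $\partial F=K^2F\setminus F$. Every translate $Kg$ that meets $F$ lies in $F\cup\partial F$. This gives the gluing property:

**(Gl)** If $x,x'\in X$ agree on $\partial F$, then the configuration equal to $x'$ on $F$ and to $x$ elsewhere belongs to $X$.

## 3. Repair entropy and the proof of Theorem A

Clearly $\tau_X(Fg)=\tau_X(F)$ and $1\le\tau_X(F)\le|L_F(X)|$. If we repair a point on $F$ and then on $F'$, the resulting pattern on $F\cup F'$ is determined by the two repair patterns used. Hence
$$\tau_X(F\cup F')\le\tau_X(F)\,\tau_X(F').$$
By the Ornstein–Weiss lemma, $|F|^{-1}\log\tau_X(F)$ converges to a limit $\rho(X)\in[0,h(X)]$ as $F$ becomes more and more invariant.

**Proposition 3.1.** *Repair entropy does not increase under factor maps, and $\rho(X\times X')\le\rho(X)+\rho(X')$. Moreover, $\rho(X)=0$ in each of the following cases.*

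* *(a) $X$ is sofic.*
* *(b) $X$ is strongly irreducible: there is a finite symmetric $K\ni e$ such that any two patterns of $X$ on finite sets $A,B$ with $KA\cap B=\varnothing$ extend to a common point of $X$.*
* *(c) $X$ has a safe symbol, that is, a symbol that can be written at any site of any point without leaving $X$.*
* *(d) There are $e^{o(|F_n|)}$ distinct extender sets $\{x|_{G\setminus F_n}:x\in X\cap[p]\}$ with $p\in L_{F_n}(X)$.*

*Proof.* Given a finite symmetric $K\ni e$, write $F^\circ=\{g:Kg\subset F\}$. Then $(F_n^\circ)$ is a Følner sequence and $|F_n^\circ|/|F_n|\to1$.

Let $\pi:X\to W\subset\mathcal B^G$ be a factor map for which $\pi(x)_g$ depends only on $x|_{Kg}$. Repairing $x$ on $F^\circ$ changes $\pi(x)$ only inside $F$, and the repair pattern determines the new image on $F^{\circ\circ}$. Therefore
$$\tau_W(F)\le\tau_X(F^\circ)\,|\mathcal B|^{|F\setminus F^{\circ\circ}|},$$
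which gives $\rho(W)\le\rho(X)$. The product inequality holds because a product of repair sets is a repair set.

(a) For an SFT, choose one filling of $F$ for each pattern occurring on $\partial F$. By (Gl) these fillings form a repair set, so $\tau_X(F)\le|\mathcal A|^{|\partial F|}$. Now pass to factors.

(b) Fix $x^0\in X$. By compactness, for every $x\in X$ some point of $X$ agrees with $x^0$ on $F^\circ$ and with $x$ outside $F$. So $\tau_X(F)\le|\mathcal A|^{|F\setminus F^\circ|}$.

(c) Here $\tau_X(F)=1$.

(d) Choosing one pattern for each extender set gives a repair set. ∎

The idea of restricting the fillings of tiles comes from [De, BMP]. Step 2 below is a form of the continuity of entropy in the Weyl pseudometric, which was used in [ŁS] to obtain intermediate entropies.

**Proof of Theorem A(1).** Since $r>\rho(X)$, the tiling theorem gives a zero-entropy tiling in which each shape $Q$ has a repair set $P_Q$ with $|P_Q|\le e^{r|Q|}$. Write the tiles as $Q_cc$ for $c\in C\subset G$, and let $U$ be the union of the finitely many shapes. For $D\subset C$ put
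$$\Omega(D)=\{x\in X:(cx)|_{Q_c}\in P_{Q_c}\text{ for all }c\in D\}.$$
Let $Z(D)$ be the closure of $G\,\Omega(D)$, and let $\varphi(D)=h(Z(D))$.

Any $x\in X$ can be repaired successively on any chosen collection of tiles. The tiles are disjoint, so the successive points converge in $X$ and no other tile is altered. In particular $\Omega(D)\neq\varnothing$. The function $\varphi$ is nonincreasing in $D$, and $\varphi(\varnothing)=h(X)\ge r$.

*Step 1: $\varphi(C)\le r$.* A pattern in $L_{F_n}(Z(C))$ is a translate of $x|_{F_ng}$ for some $x\in\Omega(C)$ and $g\in G$. It is determined by three pieces of data:

* the tiling labels on $F_ng$, with $e^{o(|F_n|)}$ choices;
* the fillings of the tiles contained in $F_ng$, with at most $e^{r|F_n|}$ choices;
* the symbols at the remaining sites.

A remaining site $k$ satisfies $UU^{-1}k\not\subset F_ng$. So there are $o(|F_n|)$ such sites, uniformly in $g$. This proves Step 1.

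*Step 2: sparse changes have a small effect.* For a finite nonempty $E\subset G$, call a set $\Delta$ *$E$-separated* if the sets $Ec$, $c\in\Delta$, are pairwise disjoint. Suppose that $D\subset D'\subset C$, that $D'\setminus D$ is $E$-separated, and that $\delta:=2|U|/|E|\le1/2$. We claim that
$$0\le\varphi(D)-\varphi(D')\le\omega(\delta),\tag{1}$$
where $\omega(\delta)=-\delta\log\delta-(1-\delta)\log(1-\delta)+\delta\log|\mathcal A|$.

Given $x\in\Omega(D)$, repair it on the tiles indexed by $D'\setminus D$ to obtain $x'\in\Omega(D')$. If such a tile $Q_cc$ meets $F_ng$, then $Ec\subset EU^{-1}F_ng$. For large $n$, the number of these tiles is therefore at most
$$|EU^{-1}F_n|/|E|\le2|F_n|/|E|.$$
Thus every pattern in $L_{F_n}(Z(D))$ is within Hamming distance $\delta|F_n|$ of a pattern in $L_{F_n}(Z(D'))$. A Hamming ball of this radius has at most $e^{\omega(\delta)|F_n|}$ elements, which proves (1).

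*Step 3: attaining $r$.* We construct sets
$$\varnothing=D_0^-\subset D_1^-\subset\cdots\subset D_1^+\subset D_0^+=C,\qquad \varphi(D_j^-)\ge r\ge\varphi(D_j^+).$$
Given $D_{j-1}^\pm$, choose a finite set $E$ with $|E|\ge4j|U|$. The graph joining distinct $c,c'$ when $Ec\cap Ec'\neq\varnothing$ has bounded degree. Greedy colouring therefore partitions $D_{j-1}^+\setminus D_{j-1}^-$ into finitely many $E$-separated sets.

Add these sets to $D_{j-1}^-$ one at a time. Two consecutive stages $D_j^-\subset D_j^+$ satisfy the required inequalities. By (1),
$$\varphi(D_j^-)-\varphi(D_j^+)\to0.$$
The set $D=\bigcup_jD_j^-$ lies between $D_j^-$ and $D_j^+$ for every $j$, so $\varphi(D)=r$. Then $Z=Z(D)\cup Y$ has entropy $\max\{r,h(Y)\}=r$. ∎

**Proof of A(2).** If the interval is a single point, take $X$ itself. Otherwise take $r$ in its interior and $Z$ as in part (1). The finite-type subsystems
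$$Z_n=\{x\in X:(gx)|_{F_n}\in L_{F_n}(Z)\text{ for all }g\in G\}$$
decrease to $Z$. They contain $Y$, and $h(Z_n)\to r$. ∎

**Proof of A(3).** We may assume that $\pi$ is one-block. For a finite set $Q$, let $P_Q$ contain one pattern $x|_Q$ for each pair $(x|_{\partial Q},\pi(x)|_Q)$ that occurs. By (Gl), every point can be repaired into $P_Q$ without changing its image. If $r>h(W)$ and $Q$ is sufficiently invariant, then
$$|P_Q|\le|\mathcal A|^{|\partial Q|}\,|L_Q(W)|\le e^{r|Q|}.$$
Run the two proofs above with these repair sets. Now $\pi(\Omega(D))=W$ for every $D$, so all the resulting subsystems map onto $W$. ∎

**Remark 3.2 (sharpness).** A minimal subshift $M$ has no proper nonempty subshift, so Theorem A gives $\rho(M)=h(M)$. Let $X=M\times\mathcal B^G$. Proposition 3.1 gives $\rho(X)=h(M)$. Every nonempty subshift of $X$ projects onto $M$, and so has entropy at least $\rho(X)$. Minimal subshifts of any prescribed entropy exist, for example, when $G$ is residually finite (F. Krieger; see [ŁS]).

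## 4. A sofic shift with no equal-entropy cover

In this section, $G$ has a finitely generated subgroup that is not virtually cyclic. We prove the last assertion of Theorem B, and hence the implication (2)⇒(3).

The rank method comes from communication complexity [MS]. Rank arguments were used in [AGMR] to study unambiguous languages of finite pictures. Here we apply the method to measures of maximal entropy.

### 4.1. An upper bound on rank

The first lemma is a form of the Lanford–Ruelle principle (compare [GP]). We include a proof that works for every $G$.

**Lemma 4.1.** *Let $\mu$ be an MME of a subshift $Z$, and let $v,w$ be patterns on a finite set $E$. Suppose that replacing an occurrence of $v$ by $w$ in a point of $Z$ always gives a point of $Z$. Then $\mu[v]\le\mu[w]$.*

*Proof.* Suppose $\mu[v]>\mu[w]$. Write $\mathsf H$ for Shannon entropy. Let $z$ have law $\mu$, and put $\eta=z|_E$.

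Consider the random operation that changes $v$ to $w$ with probability $(\mu[v]-\mu[w])/(2\mu[v])$ and fixes all other patterns. Let $\eta'$ be its output on $\eta$. The operation equalizes the probabilities of $v$ and $w$, so
$$\gamma:=\mathsf H(\eta')-\mathsf H(\eta)>0.$$

For large $n$, a greedy choice gives $k\ge|F_n|/(2|E|^2)$ disjoint right translates of $E$ inside $F_n$. Apply the operation independently on each of these blocks of $\xi=z|_{F_n}$, and call the result $\xi'$.

By independence of the operations and invariance of $\mu$, we have $\mathsf H(\xi'\mid\xi)=k\,\mathsf H(\eta'\mid\eta)$. Since $\xi=\xi'$ outside the blocks, subadditivity gives $\mathsf H(\xi\mid\xi')\le k\,\mathsf H(\eta\mid\eta')$. Hence
$$\mathsf H(\xi')-\mathsf H(\xi)=\mathsf H(\xi'\mid\xi)-\mathsf H(\xi\mid\xi')\ge k\gamma\ge\frac{\gamma|F_n|}{2|E|^2}.$$
But $\xi'$ takes values in $L_{F_n}(Z)$, and both $\log|L_{F_n}(Z)|$ and $\mathsf H(\xi)$ equal $(h(Z)+o(1))|F_n|$. This is a contradiction. ∎

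For a measure $\mu$ and finite sets $A\subset E$, define the real matrix
$$M_\mu(A,E)=\big(\mu([u]\cap[u'])\big)_{u,u'},$$
where $u$ ranges over the patterns on $A$ and $u'$ over the patterns on $E\setminus A$.

**Lemma 4.2.** *Let $X\subset\mathcal B^G$ be an SFT, with $\partial$ as in Section 2. Let $\pi:X\to W$ be a one-block factor map with $h(X)=h(W)$. Then every MME $\mu$ of $W$ satisfies*
$$\operatorname{rank}M_\mu(A,E)\le|\mathcal B|^{|\partial A|}\qquad\text{whenever }E\supset A\cup\partial A.$$

*Proof.* Lift $\mu$ to an invariant measure $\nu$ on $X$. Then $h(\nu)\ge h(\mu)=h(X)$, so $\nu$ is an MME of $X$.

For $b\in\mathcal B^{\partial A}$, let $P(b)$ be the set of patterns $p$ on $A$ such that the combined pattern $pb$ occurs in $X$. Let $q$ be a pattern on $E\setminus(A\cup\partial A)$. If $p,p'\in P(b)$, then (Gl) allows either of $pbq$ and $p'bq$ to replace the other. By Lemma 4.1 they have the same measure. So there are numbers $\lambda(b,q)$ with
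$$\nu[pbq]=\mathbf 1_{P(b)}(p)\,\lambda(b,q).$$
Summing over preimages gives
$$\mu([u]\cap[u'])=\sum_{b\in\mathcal B^{\partial A}}\big|\{p\in P(b):\pi(p)=u\}\big|\cdot\sum_{q:\,\pi(bq)=u'}\lambda(b,q).$$
Each $b$ contributes a matrix of rank at most one. ∎

### 4.2. Rows and columns in a group

For a finite symmetric generating set $S\ni e$ of a group $H$, the Cayley graph joins $g$ to $sg$ for $s\in S\setminus\{e\}$. Right translations are automorphisms of this graph. The graph is *one-ended* if removing any finite set leaves exactly one infinite component. That component then has finite complement.

**Lemma 4.3.** *There are a subgroup $H\le G$, a finite symmetric generating set $S\ni e$ of $H$, and a constant $c>0$ with the following properties.*

* *The Cayley graph of $H$ is one-ended.*
* *For every finite $A\subset H$, there are two partitions $\mathcal R,\mathcal C$ of $H$ into infinite connected sets such that at least $c|A|$ pairs $(R,C)\in\mathcal R\times\mathcal C$ satisfy $R\cap C\cap A\ne\varnothing$.*

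*Proof.* If $G$ contains $\mathbb Z^2$, take $H=\mathbb Z^2$ with its usual generators, the partitions into rows and columns, and $c=1$. This is the only case needed for Weiss's question.

Otherwise, let $H$ be any finitely generated subgroup that is not virtually cyclic, and let $S\ni e$ be any finite symmetric generating set. The group $H$ is amenable. Two-ended groups are virtually cyclic, and groups with infinitely many ends are nonamenable by Stallings' theorem [St]. So $H$ is one-ended.

A finitely generated virtually nilpotent group either is virtually cyclic or contains $\mathbb Z^2$. So $H$ is not virtually nilpotent. By Gromov's theorem, in the form proved in [DW], its balls of radius $n$ have at least $c_dn^d$ elements for every $d$, with $c_d>0$. By Varopoulos' theorem [VSC, Chapter VI], such a growth bound implies $p_n(e,e)=O(n^{-d/2})$, where $p_n$ is the $n$-step transition probability of simple random walk. In particular,
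$$p_n(e,e)=O(n^{-5}),$$
and the walk is transient.

Let $\mathcal R$ and $\mathcal C$ be the partitions into components of two independent wired uniform spanning forests of the Cayley graph. We use the following facts from [BLPS]. The law of this forest is invariant under automorphisms, and all its components are infinite. On a transient graph it is generated by Wilson's algorithm rooted at infinity [BLPS, Theorem 5.1].

Starting that algorithm with $e$ and then $g$ shows the following. The probability that $e$ and $g$ lie in the same component is at most the probability that independent random walks from $e$ and $g$ intersect. By a union bound and symmetry, this is at most $\sum_{i,j\ge0}p_{i+j}(e,g)$.

Let $J(g)$ be the intersection of the $\mathcal R$-class and the $\mathcal C$-class of $g$. By independence,
$$\mathbb E|J(e)|\le\sum_{g\in H}\Big(\sum_{i,j\ge0}p_{i+j}(e,g)\Big)^2=\sum_{n\ge0}\binom{n+3}{3}p_n(e,e)<\infty.$$
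Thus $c:=\mathbb E\big[1/|J(e)|\big]>0$. The number of pairs $(R,C)$ whose intersection meets $A$ is
$$\sum_{a\in A}\frac1{|J(a)\cap A|}\ \ge\ \sum_{a\in A}\frac1{|J(a)|}.$$
The right side has expectation $c|A|$, so some realization of $(\mathcal R,\mathcal C)$ is as required. ∎

Fix $H$, $S$ and $c$ as in this lemma.

### 4.3. The shift of satisfiable constraints

Let
$$\Sigma=\{0,1\}^3\times\{0,1,2\}^3.$$
A *constraint* is a subset of $\Sigma^S$. The constraints form a finite alphabet, which includes the trivial constraint $\top=\Sigma^S$. An assignment $z\in\Sigma^G$ *satisfies* a pattern or configuration of constraints $y$ if
$$(z_{sg})_{s\in S}\in y_g\qquad\text{for every }g\text{ in the domain of }y.$$

Let $\mathrm{Sat}$ be the set of satisfiable configurations of constraints on $G$. The pairs $(y,z)$ in which $z$ satisfies $y$ form an SFT, so $\mathrm{Sat}$ is a sofic shift. The symbol $\top$ is safe.

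If $S^2A\cap B=\varnothing$, then the constraints on $A$ and those on $B$ involve disjoint sets of variables. Satisfiable patterns on $A$ and $B$ can therefore be combined, with $\top$ everywhere else. So $\mathrm{Sat}$ is strongly irreducible.

**Lemma 4.4.** *Let $\mu$ be an MME of $\mathrm{Sat}$, and let $F,E$ be finite sets with $S^2F\subset E$. Then $\kappa:=\mu[\top^E]>0$. If a pattern $u$ on $E$ equals $\top$ outside $F$, then $\mu[u]=\kappa$ when $u$ is satisfiable, and $\mu[u]=0$ otherwise.*

*Proof.* Any pattern $v$ on $E$ can be replaced by $\top^E$. By Lemma 4.1, $\mu[v]\le\kappa$ for all $v$, and so $\kappa>0$. Unsatisfiable patterns do not occur in $\mathrm{Sat}$ and have measure zero.

Now let $z'$ satisfy $u$. Suppose that $y|_E=\top^E$ and that $z$ satisfies $y$. No constraint outside $E$ involves a variable in $SF$. So the assignment equal to $z'$ on $SF$ and to $z$ elsewhere satisfies the configuration obtained from $y$ by writing $u$ on $E$. Lemma 4.1 now gives $\kappa\le\mu[u]$. ∎

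The next lemma encodes the question of whether two sets intersect. One set is stored inside a given region and the other outside it.

**Lemma 4.5.** *Let $A\subset H$ be finite and nonempty. There are a finite set $P$ with $|P|\ge c|A|$, a finite set $T\subset H$, and patterns of constraints $y^{\alpha,\beta}$ on $T$, indexed by subsets $\alpha,\beta\subset P$, such that:*

* *the restriction of $y^{\alpha,\beta}$ to $T\cap A$ depends only on $\alpha$;*
* *its restriction to $T\setminus A$ depends only on $\beta$;*
* *$y^{\alpha,\beta}$ is satisfiable if and only if $\alpha\cap\beta\ne\varnothing$.*

*Proof.* Take $\mathcal R,\mathcal C$ from Lemma 4.3. Let $P$ be the set of pairs $p=(R,C)$ for which $R\cap C\cap A\ne\varnothing$, and choose a vertex $a_p$ in this intersection.

*Wires.* For each $p=(R,C)\in P$ in turn, choose a finite path $\gamma_p$ from $R$ to $C$ that avoids $A$ and all previously chosen paths. This is possible because the graph is one-ended and $R,C$ are infinite. Let $b_p\in C$ be the last vertex of $\gamma_p$. Then $b_p\notin A$.

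Form an indexed family of connected sets, called *wires*, as follows. Each $C\in\mathcal C$ that meets $A$ gives the wire $C$. Each $R\in\mathcal R$ that meets $A$ gives the wire
$$R\cup\bigcup_{C:\,(R,C)\in P}\gamma_{(R,C)}.$$
A vertex lies in one member of $\mathcal R$, one member of $\mathcal C$, and at most one path. So it lies in at most three wires. Each $p\in P$ determines two wires, both of which contain $a_p$ and $b_p$. Distinct elements of $P$ determine distinct pairs of wires.

Shrink each wire to a finite connected subset that still contains its designated vertices $a_p,b_p$. Choose a base vertex in each wire. Let $T$ be the vertex set of a finite rooted subtree of the Cayley graph that contains all vertices of all wires.

*Constraints.* The variable $z_v\in\Sigma$ at $v\in T$ consists of three bits and a vector $n(v)\in\{0,1,2\}^3$. Assign a separate bit to each wire through $v$, and call that wire *active at $v$* if its bit is $1$. Define $f(v)=(f_1(v),f_2(v),f_3(v))$, a function of the bits at $v$, as follows:

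* $f_1(v)$ is the number of wires that have base vertex $v$ and are active at $v$;
* $f_2(v)$ is the number of $p\in\alpha$ such that $a_p=v$ and both wires of $p$ are active at $v$;
* $f_3(v)$ is the number of $p\in\beta$ such that $b_p=v$ and both wires of $p$ are active at $v$.

The constraint $y^{\alpha,\beta}_v$ imposes three conditions:

1. For each wire through $v$, its bit at $v$ equals its bit at every neighbour of $v$ in that wire.
2. The equation $n(v)=f(v)+\sum_{v'\text{ a child of }v}n(v')$ holds in $\mathbb Z^3$.
3. If $v$ is the root, then $n(v)=(2,1,1)$.

These conditions involve only the variables on $Sv$. The set $\alpha$ enters only at the vertices $a_p\in A$, and $\beta$ enters only at the vertices $b_p\notin A$.

*Satisfiability.* In a satisfying assignment, each wire is active at all of its vertices or at none, and $\sum_vf(v)=(2,1,1)$. Thus exactly two wires are active. They are the wires of some $p\in\alpha$ and also of some $p'\in\beta$. Hence $p=p'\in\alpha\cap\beta$.

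Conversely, given $p\in\alpha\cap\beta$, activate exactly the two wires of $p$. Then $\sum_vf(v)=(2,1,1)$. Let $n(v)$ be the sum of $f$ over the subtree rooted at $v$. These vectors lie in $\{0,1,2\}^3$, and all constraints hold. ∎

### 4.4. The contradiction

Suppose that $\mathrm{Sat}$ has an SFT cover $X\subset\mathcal B^G$ of equal entropy. We may take the factor map to be one-block. Let $\mu$ be an MME of $\mathrm{Sat}$, and let $A\subset G$ be any finite nonempty set.

Let $Ht_1,\dots,Ht_k$ be the cosets that meet $A$. Each is infinite and is connected by the edges $g\sim sg$. So each contains a point of $SA\setminus A$, and
$$k\le|SA\setminus A|.$$

Apply Lemma 4.5 to $At_i^{-1}\cap H$, and translate the resulting patterns to $Ht_i$. This gives nonempty sets $P_i$ whose sizes $m_i$ satisfy $\sum_im_i\ge c|A|$. Let $F$ be the union of the domains of the translated patterns, and put $E=S^2F\cup A\cup\partial A$.

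Given tuples $\alpha=(\alpha_i)$ and $\beta=(\beta_i)$ with $\alpha_i,\beta_i\subset P_i$, combine the corresponding $k$ patterns and fill $E\setminus F$ with $\top$. The restriction $u_\alpha$ of the result to $A$ depends only on $\alpha$. Its restriction $u'_\beta$ to $E\setminus A$ depends only on $\beta$. Different cosets involve disjoint sets of variables, so Lemmas 4.4 and 4.5 give
$$\mu([u_\alpha]\cap[u'_\beta])=\kappa\prod_{i=1}^k\mathbf 1[\alpha_i\cap\beta_i\ne\varnothing],\qquad\kappa>0.\tag{2}$$

The disjointness matrix of the subsets of an $m$-element set is
$$\begin{pmatrix}1&1\\1&0\end{pmatrix}^{\otimes m},$$
which is invertible. The intersection matrix is the all-ones matrix minus this matrix. For $m\ge1$, its rank is therefore at least $2^m-1\ge2^{m-1}$. Rank is multiplicative under tensor products, so (2) and Lemma 4.2 yield
$$2^{\,c|A|-|SA\setminus A|}\ \le\ \prod_{i=1}^k2^{m_i-1}\ \le\ \operatorname{rank}M_\mu(A,E)\ \le\ |\mathcal B|^{|\partial A|}.$$

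Take $A=F_n$, take logarithms, divide by $|F_n|$, and let $n\to\infty$. We obtain $c\log2\le0$, a contradiction. Since factor maps do not increase entropy, every SFT cover of $\mathrm{Sat}$ has entropy strictly greater than $h(\mathrm{Sat})$. ∎

Applying Theorem A(3) to the product of a cover with a large full shift gives the following.

**Corollary 4.6.** *The entropies of the SFT covers of $\mathrm{Sat}$ form a dense subset of $[h(\mathrm{Sat}),\infty)$ that omits the left endpoint.*

## 5. Covers with zero entropy gap

The implication (1)⇒(2) of Theorem B is immediate. It remains to prove (3)⇒(1).

**Lemma 5.1.** *Every sofic shift $W$ over an infinite virtually cyclic group $H$ has an SFT cover whose fibres have bounded size.*

*Proof.* Choose an infinite cyclic normal subgroup $N=\langle a\rangle$ of finite index, with coset representatives $t_1,\dots,t_k$. Grouping the coordinates $t_1n,\dots,t_kn$ for each $n\in N$ turns any $H$-subshift into an $N$-subshift. One is an SFT if and only if the other is. Indeed, the $H$-translates of finitely many patterns are the $N$-translates of finitely many patterns. Conversely, a pattern forbidden in an $H$-subshift may be forbidden at all of its $H$-translates.

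Thus $W$ is sofic as an $N$-shift. A right-resolving presentation [LM, §3.3] gives an $N$-SFT $X_0$ and an $N$-factor map $\pi_0:X_0\to W$ that is at most $M_0$-to-one, for some $M_0$. Define
$$X=\{\xi:H\to X_0\ :\ \xi(ng)=n\xi(g),\ \ \pi_0(\xi(g))=g\,\pi_0(\xi(e))\ \text{ for all }n\in N,\ g\in H\}.$$
The group $H$ acts on $X$ by $(g'\xi)(g)=\xi(gg')$, and the map $\pi(\xi)=\pi_0(\xi(e))$ is $H$-equivariant.

Evaluation at $t_1,\dots,t_k$ identifies $X$ with
$$\{(x_1,\dots,x_k)\in X_0^k:\ t_1^{-1}\pi_0(x_1)=\dots=t_k^{-1}\pi_0(x_k)\},$$
and $\pi$ becomes the common value. So $\pi$ is onto and at most $M_0^k$-to-one.

The element $a$ acts on the $i$th coordinate by $t_iat_i^{-1}=a^{\pm1}$. With this action, $X_0^k$ is conjugate to an $N$-SFT, and the maps $t_i^{-1}\pi_0$ are continuous and $N$-equivariant. Equality of such maps is a local condition, so $X$ is conjugate to an $N$-SFT. In particular $H$ acts expansively on the zero-dimensional compact space $X$. Hence $X$ is conjugate to an $H$-subshift, and this subshift is an SFT by the first paragraph. ∎

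**Proof of (3)⇒(1).** For $H\le G$ and an $H$-subshift $V$, the *free extension* of $V$ is the $G$-subshift
$$\{x:(gx)|_H\in V\text{ for all }g\in G\}.$$
Its points are obtained by filling the cosets $Hg$ independently. Free extension preserves SFTs and one-block factor maps.

Let $W$ be a sofic $G$-shift, and write it as a one-block image of an SFT. The defining window of that SFT generates a finitely generated subgroup $H$, which is virtually cyclic by (3). Then $W$ is the free extension of a sofic $H$-shift $W_H$. If $H$ is finite, then $W$ is itself an SFT, and the identity map is the required cover.

Suppose that $H$ is infinite. By Lemma 5.1, $W_H$ has a one-block SFT cover $\pi_H:X_H\to W_H$ that is at most $M$-to-one, for some $M$. Let $\pi:X\to W$ be its free extension, and let $\mathcal B$ be the alphabet of $X$.

With $a$ and $t_i$ as in Lemma 5.1, fix $\ell\ge1$ and put
$$T=\{t_ia^j:1\le i\le k,\ 0\le j<\ell\}.$$
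Right translates of $T$ tile $H$, and hence tile $G$. There is a finite set $T'$ with $T\subset T'\subset H$ such that, for $x\in X_H$, the pattern $\pi_H(x)|_{T'}$ leaves at most $M$ possibilities for $x|_T$. Otherwise, compactness would give $M+1$ points in one fibre with distinct restrictions to $T$.

In a fixed tiling of $G$ by right translates of $T$, all but $o(|F_n|)$ sites of $F_n$ lie in tiles $Tg$ with $T'g\subset F_n$. Therefore every subshift $Z\subset X$ satisfies
$$|L_{F_n}(Z)|\le|L_{F_n}(\pi Z)|\cdot M^{|F_n|/|T|}\cdot|\mathcal B|^{o(|F_n|)}.$$
It follows that $h(Z)-h(\pi Z)\le(\log M)/(k\ell)$. Since $\ell$ was arbitrary, $\mathcal H(\pi)=0$. This completes the proof of Theorem B. ∎

## References

[AGMR] M. Anselmo, D. Giammarresi, M. Madonia, A. Restivo, *Unambiguous recognizable two-dimensional languages*, RAIRO Theor. Inform. Appl. 40 (2006).

[Ba] S. Barbieri, *On the entropies of subshifts of finite type on countable amenable groups*, arXiv:1905.10015.

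[BLPS] I. Benjamini, R. Lyons, Y. Peres, O. Schramm, *Uniform spanning forests*, Ann. Probab. 29 (2001).

[BMP] R. Bland, K. McGoff, R. Pavlov, *Subsystem entropies of shifts of finite type and sofic shifts on countable amenable groups*, arXiv:2201.01991.

[Bo] M. Boyle, *Open problems in symbolic dynamics*, Contemp. Math. 469 (2008), 69–118.

[CGPV] A. Callard, P. Guillon, L. Paviet Salomon, P. Vanier, *Pimp my fixpoint: sofic realization of multidimensional substitution-based shift spaces*, arXiv:2609.28207.

[De] A. Desai, *Subsystem entropy for $\mathbb Z^d$ sofic shifts*, Indag. Math. 17 (2006).

[DHZ] T. Downarowicz, D. Huczek, G. Zhang, *Tilings of amenable groups*, J. Reine Angew. Math. 747 (2019).

[DW] L. van den Dries, A. Wilkie, *Gromov's theorem on groups of polynomial growth and elementary logic*, J. Algebra 89 (1984).

[FT] J. Frisch, O. Tamuz, *Symbolic dynamics on amenable groups: the entropy of generic shifts*, arXiv:1503.06251.

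[GP] F. García-Ramos, R. Pavlov, *Extender sets and measures of maximal entropy for subshifts*, J. London Math. Soc. 100 (2019).

[HK] D. Huczek, S. Kopacz, *Factoring strongly irreducible group shift actions onto full shifts of lower entropy*, arXiv:2106.10687.

[KL] D. Kerr, H. Li, *Ergodic Theory: Independence and Dichotomies*, Springer, 2016.

[ŁS] M. Łącka, M. Straszak, *Quasi-uniform convergence in dynamical systems generated by an amenable group action*, arXiv:1610.09675.

[LM] D. Lind, B. Marcus, *An Introduction to Symbolic Dynamics and Coding*, Cambridge University Press, 1995.

[MS] K. Mehlhorn, E. Schmidt, *Las Vegas is better than determinism in VLSI and distributed computing*, Proc. STOC 1982.

[St] J. Stallings, *Group Theory and Three-Dimensional Manifolds*, Yale University Press, 1971.

[VSC] N. Varopoulos, L. Saloff-Coste, T. Coulhon, *Analysis and Geometry on Groups*, Cambridge University Press, 1992.
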